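\documentclass[11pt,oneside]{amsart}
\usepackage{fullpage}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
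\newcommand{\fL}{\mathfrak{L}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Rel}{\mathrm{Rel}}
\newcommand{\Ob}{\mathrm{Ob}}
\newcommand{\ob}{\mathrm{ob}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Nm}{\mathrm{Nm}}

\begin{document}

\title[Algebraicity of local heights of special cycles]{Gross--Zagier algebraicity for special cycles of arbitrary codimension on unitary Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider special cycles with coefficients on compact unitary Shimura varieties. If a combination of such cycles annihilates all cusp forms, we prove that its archimedean height against any homologically trivial cycle with coefficients is a combination of logarithms of algebraic numbers, whose valuations give the $\ell$-adic local heights. This is an analogue, in every codimension, of the algebraicity conjecture of Gross and Zagier.
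\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
This paper is about local heights of special cycles on unitary Shimura varieties. At a finite place these heights come from intersection numbers of Kudla--Rapoport type \cite{KR}. Over a ramified prime and at self-dual level, the support of the intersections was determined by Shi \cite{Shi}, and the intersection numbers by He, Li, Shi and Yang \cite{HLSY}. At an archimedean place the local height is the integral of a Green current, and in general it has no finite expression. We show that, for those combinations of special cycles on which all cusp forms vanish, one algebraic quantity governs the local heights at all places. The level is arbitrary and no integral model is used.

Our cycles carry nontrivial coefficients in the sense of Funke and Millson \cite{FM}; see also Liu \cite{Liu}. With trivial coefficients the result would follow from modularity in the Chow group, which is a theorem of Raum \cite{Rau}. With nontrivial coefficients that modularity is not known in general, and the prototype of our statement is the conjecture of Gross and Zagier \cite[V.4]{GZ} on CM values of higher Green functions. S.~Zhang \cite{ZhS} interpreted these values as archimedean heights of Heegner cycles. After work of Mellit \cite{Me}, Viazovska \cite{Vi}, Bruinier--Ehlen--Yang \cite{BEY} and Y.~Li \cite{Li}, the conjecture was proved by Bruinier, Li and Yang \cite{BLY}. All of these works pair a divisor with a point. Our aim is the case of higher codimension.

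\subsection{Results on local heights}\label{subsec:introlocal}
Let $E\subset\Qb\subset\C$ be a CM field whose totally real subfield $F$ has degree $d\geq 2$. Let $V$ be a Hermitian space of dimension $n$ over $E$, of signature $(n-1,1)$ at the given real place of $F$ and positive definite at the others. Hermitian forms are conjugate linear in the first variable. A neat congruence subgroup $\Gamma\subset\SU(V)$ defines a ball quotient $X=X_\Gamma$, which is smooth and projective over $\Qb$.

Fix integers $a,b\geq1$ and $1\leq r\leq n/2$. Let $L=L_r$ be the relative Chow motive over $X$, with complex coefficients, attached to the representation of highest weight
\[(\underbrace{a,\dots,a}_{r},0,\dots,0,\underbrace{-b,\dots,-b}_{r}).\]
It is cut out of an abelian scheme $\cA\to X$. Let $\cS=\cS(V(\bA_f)^r)$ be the Schwartz space. A totally positive definite Hermitian $r\times r$ matrix $T$ and a $\Gamma$-invariant $\phi\in\cS$ define a special cycle $Z(T,\phi)\in\CH^r(X,L)$; see Section \ref{subsec:cycles}.

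Let $\kappa$ be the weight which equals $n+a+b$ at the given place of $F$ and $n$ at the other real places. Consider a family of formal series $f_\phi(\tau)=\sum_{T\gg0}\xi_T(\phi)q^T$ depending linearly on $\phi\in\cS$. We call it \emph{modular} if every $f_\phi$ converges absolutely on the product of $d$ Hermitian half-spaces and
\begin{equation}\label{eq:modular}
f_{\omega(\gamma)\phi}(\gamma\tau)=j(\gamma,\tau)^{\kappa}f_\phi(\tau)\qquad\text{for all }\gamma\in\SU(r,r)(F).
\end{equation}
Here $\omega$ is the Weil representation and $j$ is the usual determinant automorphy factor. The $f_\phi$ are then cusp forms. A \emph{modular relation} is a finite sum $\bc=\sum_i(T_i,\phi_i)\in\bigoplus_{T\gg 0}\cS$ such that $\sum_i\xi_{T_i}(\phi_i)=0$ for every modular family. We put $Z(\bc)=\sum_iZ(T_i,\phi_i)$, at any level $\Gamma$ fixing the $\phi_i$. Such relations are plentiful, because spaces of cusp forms are finite dimensional.

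We pair $Z(\bc)$ with classes $W\in\CH_{r-1}(X,L^\vee)$. We call $W$ a \emph{cycle with coefficients} if it is represented by a cycle on $\cA$ whose image in $X$ has dimension at most $r-1$. Special cycles of codimension $n-r$ give examples, but $W$ need not be special.

A \emph{realization} $\nu$ is either an embedding $\sigma:\Qb\to\C$ or a prime $\ell$. A cycle is \emph{null} if its classes in absolute Hodge cohomology and in continuous $\ell$-adic cohomology vanish for all $\sigma$ and $\ell$. A null cycle $R$ and a disjoint homologically trivial cycle $W$ have linking periods $\langle R,W\rangle_\nu$, recalled in Section \ref{sec:periods}. For cycles with rational coefficients defined over a number field $k$, these lie in $\C^\times\otimes\Q$ when $\nu=\sigma$, and in $H^1(k,\Q_\ell(1))$ when $\nu=\ell$. Up to normalization, $\log|\langle R,W\rangle_\sigma|$ is the archimedean height, and the valuation of $\langle R,W\rangle_\ell$ at a place $v\nmid\ell$ is Beilinson's local index \cite{Be}.

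\begin{theorem}\label{thm:introA}
Let $\bc$ be a modular relation and let $R=Z(\bc)$.
\begin{enumerate}[leftmargin=*,label=(\roman*)]
\item $R$ is null.
\item Let $W\in\CH_{r-1}(X,L^\vee)$ be a homologically trivial cycle with coefficients, and represent $R$ and $W$ by disjoint cycles on $\cA$. Then there is a unique $\alpha\in\Qb^\times\otimes\C$ whose image in every realization $\nu$ is $\langle R,W\rangle_\nu$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:introB}
Suppose that these cycles are defined over a number field $k$ and have coefficients in a number field $k'\subset\C$. Then there are finitely many $\alpha_i\in k^\times$ and $c_i\in k'$ with the following properties.
\begin{enumerate}[leftmargin=*,label=(\roman*)]
\item For each $\sigma:k\to\C$, the archimedean height of $R$ and $W$ is $\sum_ic_i\log|\sigma(\alpha_i)|$.
\item For each finite place $v$ of $k$ and each $\ell$ prime to $v$, the $\ell$-adic local index of $R$ and $W$ is $\sum_ic_i\,\mathrm{ord}_v(\alpha_i)$. In particular it lies in $k'$ and does not depend on $\ell$.
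\item With the weights of the product formula, the local heights add up to zero.
\end{enumerate}
\end{corollary}

Part (ii) includes the ramified primes and all other primes of bad reduction. If $n\geq3r-1$, then $H^{2r-2}(X,L)=0$ by \cite{VZ}, so every $W$ is homologically trivial.

\subsection{Results on generating series}
Call a class $R\in\CH^r(X,L)$ \emph{negligible} if it satisfies both conclusions of Theorem \ref{thm:introA}. We prove that theorem in the following form.

\begin{theorem}\label{thm:introC}
Let $\lambda$ be a linear form on $\varinjlim_\Gamma\CH^r(X_\Gamma,L)$ which vanishes on negligible classes. Then the family $\sum_{T\gg0}\lambda(Z(T,\phi))q^T$ is modular.
\end{theorem}

The conjectures of Beilinson and Bloch predict that null cycles vanish in the Chow group. We do not prove this for $Z(\bc)$; Theorem \ref{thm:introA} establishes its consequence for heights unconditionally. We also do not treat $F=\Q$, so the case $r=1$ is a counterpart of the original conjecture on modular curves and does not contain it.

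The proof computes no Green current. The failure of a period to be algebraic is measured by an obstruction which is invariant under algebraic equivalence. For $r=1$ we add several definite spaces to $V$ and split the test cycle into pieces, each of which moves along a Shimura subvariety. By strong approximation, a product of difference operators kills the obstruction. On generating series these operators act as multiplication by differences of theta series, which can be divided out. The general case follows from the case $r=1$ by an automatic convergence argument.

Several of these ideas have earlier sources. Comparing CM points inside a Shimura subvariety over a larger field is close to Li's treatment of differences of CM values \cite{Li}. Division by theta series is used by Yuan, Zhang and Zhang \cite{YZZ}. The passage from divisors to higher codimension follows W.~Zhang \cite{ZhW} and Bruinier--Raum \cite{BR}, and our convergence estimate adapts Pollack's argument \cite{Po}. Automatic convergence over CM fields is proved in \cite{Rau}; we include a proof in the form that we need.

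Section \ref{sec:periods} constructs the obstruction. Section \ref{sec:cycles} defines the special cycles and collects their formal properties. The case $r=1$ is proved in Section \ref{sec:divisors}, and the general case in Section \ref{sec:higher}.

\section{Periods of null cycles}\label{sec:periods}
The material of this section is a form of the biextension of Bloch and Beilinson; see \cite{Bl}, \cite{Be} and \cite{Be2}. Let $\cA$ be any smooth projective variety over $\Qb$. Cycles have rational coefficients until the last paragraph of the section.

\subsection{Linking periods}
Let $H^i_\sigma(\,\cdot\,,j)$ be absolute Hodge cohomology with coefficients $\Q(j)$, after base change by $\sigma$. Let $H^i_\ell(\,\cdot\,,j)$ be the direct limit, over number fields of definition, of continuous \'etale cohomology with coefficients $\Q_\ell(j)$. Put $\bK_\nu=H^1_\nu(\mathrm{Spec}\,\Qb,1)$, so that
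\[\bK_\sigma=\C^\times\otimes\Q,\qquad \bK_\ell=\varinjlim_kH^1(k,\Q_\ell(1)).\]
The group $\Qb^\times\otimes\Q$ injects into each $\bK_\nu$. Define
\[\Ob=\Big(\prod_\nu\bK_\nu\Big)\Big/(\Qb^\times\otimes\Q).\]

Let $R$ be a null cycle of codimension $p$, and let $W$ be a homologically trivial cycle of dimension $p-1$ disjoint from it. Choose $\eta\in H^{2p-1}_\nu(\cA\setminus|R|,p)$ whose boundary is the class of $R$ with support in $|R|$. Restrict $\eta$ to resolutions of the components of $W$ and push forward to the point. This gives
\[\langle R,W\rangle_\nu=\int_W\eta\in\bK_\nu.\]
It does not depend on $\eta$, because
\begin{equation}\label{eq:indep}
\int_W\eta_0=0\qquad\text{for all }\eta_0\in H^{2p-1}_\nu(\cA,p).
\end{equation}
Indeed, $\eta_0$ vanishes in geometric cohomology for weight reasons, and the class of $W$ vanishes there by assumption. Their product therefore lies in the second step of the Leray filtration over the point, and that step is zero in $\bK_\nu$.

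\subsection{The obstruction pairing}
\begin{proposition}\label{prop:ob}
The image $\ob(R,W)$ of $(\langle R,W\rangle_\nu)_\nu$ in $\Ob$ depends only on the rational equivalence classes of $R$ and $W$. It defines a bilinear pairing between null classes and homologically trivial classes, with the following properties.
\begin{enumerate}[leftmargin=*,label=(\roman*)]
\item If $g$ is a correspondence from $\cA'$ to $\cA$ and $W'$ is homologically trivial on $\cA'$, then $\ob(g^*R,W')=\ob(R,g_*W')$.
\item If $W$ is algebraically equivalent to zero, then $\ob(R,W)=0$.
\end{enumerate}
\end{proposition}
\begin{proof}
We use Voevodsky's triangulated category of geometric motives over $\Qb$ with rational coefficients. Its Hodge and $\ell$-adic realizations are exact tensor functors which compute the groups $H_\nu$ and respect cycle classes; see \cite{Hu} and \cite{Iv}. In the $\ell$-adic case one works over a number field of definition and passes to the limit.

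Put $N=M(\cA)(1-p)[2-2p]$. The classes of $R$ and $W$ are morphisms $\rho:N\to\Q(1)[2]$ and $w:\Q\to N$. Form a distinguished triangle
\[\Q(1)[1]\longrightarrow C\longrightarrow N\xrightarrow{\ \rho\ }\Q(1)[2].\]
Since $\Hom(\Q,\Q(1)[2])=0$, the map $w$ lifts to $\tilde w:\Q\to C$. The lift is unique up to $\Hom(\Q,\Q(1)[1])=\Qb^\times\otimes\Q$. Since $R$ is null, the triangle splits in each realization, and we choose a retraction $s_\nu:C_\nu\to\Q(1)[1]_\nu$. By \eqref{eq:indep}, the element $s_\nu\tilde w\in\bK_\nu$ does not depend on $s_\nu$. So the class of $(s_\nu\tilde w)_\nu$ in $\Ob$ depends only on $\rho$ and $w$.

Suppose that $R$ and $W$ are disjoint. Then $\rho$ factors through the motive of $\cA$ with support in $|R|$. Hence $M(\cA\setminus|R|)(1-p)[2-2p]\to N$ lifts to $C$, in such a way that $s_\nu$ pulls back, up to a universal sign, to a class $\eta$ as above. As $w$ factors through this motive, the class just constructed is $\ob(R,W)$ up to that sign. Bilinearity follows from the moving lemma.

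A morphism $g:N'\to N$ extends to a morphism from the triangle of $\rho g$ to the triangle of $\rho$ which is the identity on $\Q(1)[1]$. Lifts push forward and retractions pull back along it, which proves (i). By (i), it is enough to prove (ii) on a curve. There a null divisor class is zero, by Abel's theorem.
\end{proof}

From now on Chow groups and motives have complex coefficients. The cycle classes, the periods and the pairing $\ob$ are extended by $\otimes_\Q\C$. The conclusion of Theorem \ref{thm:introA}(ii) says exactly that $\ob(R,W)=0$.

\section{Special cycles on unitary Shimura varieties}\label{sec:cycles}
\subsection{Shimura varieties and motives}
Put $V_+=V\otimes_E\C$ and $V_-=V_+^\vee$. For $x\in V$ write $\bar x=(x,\cdot)\in V_-$. Let $D$ be the ball of negative lines in $V_+$, so that $X(\C)=\Gamma\backslash D$. A point $z\in D$ defines a polarizable Hodge structure $V_z$ of weight zero on the $\Q$-vector space $V$. The line $z$ has type $(-1,1)$, its conjugate has type $(1,-1)$, and the rest has type $(0,0)$.

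The variety $X$ is a connected Shimura variety of the kind considered in \cite{RSZ} and \cite[Section 4]{Shi}. It carries an abelian scheme $A$ and a constant CM abelian variety $A_0$, both defined over $\Qb$ and taken up to isogeny, with actions of $E$ such that
\[V_z=\Hom_E(H_1(A_0),H_1(A_z)).\]
Let $M$ be the direct summand of the relative Chow motive $h_1(A_0)^\vee\otimes h_1(A)$ on which both actions of $E$ are through $E\subset\C$. Its Betti realization is the local system $V_+$.

Suppose that $V=N\oplus V'$ is an orthogonal decomposition with $N$ totally positive. Suppose also that $V'$ is a Hermitian space over a CM field $K\supset E$, whose form over $E$ is obtained by applying $\tr_{K/E}$. Then
\[V_+=N_+\oplus\bigoplus_\psi V'_\psi,\]
where $\psi$ runs over the $E$-embeddings $K\to\C$. Exactly one $V'_\psi$ contains negative lines, and these form a ball $D'\subset D$. The quotient $Y$ of $D'$ by $\Gamma\cap\SU(V'/K)$ is a connected smooth projective variety with a finite unramified map to $X$, defined over $\Qb$.

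\begin{lemma}\label{lem:functor}
There is a tensor functor from representations of $\prod_\psi\GL(V'_\psi)$ to Chow motives over $Y$ which sends $V_+$ to $M|_Y$ and lifts the associated local systems. These functors are compatible with restriction to smaller varieties $Y$ of this kind.
\end{lemma}
\begin{proof}
Over $Y$, the elements of $N$ are homomorphisms $A_0\to A$, and $K$ acts on the complementary isogeny factor of $A$. Hence $M|_Y=(N_+\otimes\one)\oplus\bigoplus_\psi M_\psi$, where $M_\psi$ has rank $m_\psi=\dim V'_\psi$. The motives $h_1$ are oddly finite dimensional \cite{Ku}, so $M_\psi$ is evenly finite dimensional, and therefore $\wedge^{m_\psi+1}M_\psi=0$ \cite[Section 9.1]{AK}. A dualizable object of rank $m$ killed by $\wedge^{m+1}$ defines a tensor functor on representations of $\GL_m$, unique up to unique isomorphism \cite[Section 10]{De}. Uniqueness gives the compatibility.
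\end{proof}
Compare \cite{An} for this construction. In particular, an invariant vector in a representation gives a morphism from $\one$ to the corresponding motive. We denote a representation and its motive by the same letter.

A representation $L$ of $\GL(V_+)$ gives a motive over $X$ of the form $(\cA,e,t)$. Here $\cA\to X$ is an abelian scheme, $e$ is a relative projector and $t$ is a Tate twist. Thus
\[\CH^r(X,L)=e\,\CH^{r+t}(\cA),\qquad \CH_{r-1}(X,L^\vee)={}^{\mathrm t}e\,\CH_{r+t-1}(\cA),\]
and Section \ref{sec:periods} applies to these groups.

\subsection{Definition of the special cycles}\label{subsec:cycles}
Let $\cH_r(V)$ be the space of polynomials $p$ on $V_+^r\times V_-^r$ such that
\[p(xg,yg')=\det(g)^a\det(g')^b\,p(x,y),\qquad \sum_k\frac{\partial^2p}{\partial x_{ki}\,\partial y_{kj}}=0\]
for all $g,g'\in\GL_r(\C)$ and all $i,j$, where coordinates are taken in dual bases. It is an irreducible representation of $\GL(V_+)$ \cite{KV}, and its dual is the representation $L_r=L_r(V)$ of the introduction. For $x\in V^r$, let $P(x)\in L_r$ be evaluation at $(x,\bar x)$.

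Suppose that the Gram matrix $(x,x)$ is totally positive definite, and let $U$ be the span of $x$. The construction above with $N=U$ and $K=E$ gives $\iota_U:X_U\to X$. The vector $P(x)$ is invariant under $\GL(U^\perp_+)$, so it defines an element of $\CH^0(X_U,L_r)$.

\begin{definition}
Put $Z(x)=\iota_{U*}P(x)\in\CH^r(X,L_r)$. For $\phi\in\cS$ fixed by $\Gamma$, put
\[Z(T,\phi)=\sum_{x\in\Gamma\backslash V^r,\ (x,x)=T}\phi(x)Z(x).\]
\end{definition}
The sum is finite and is compatible with pullback as $\Gamma$ shrinks. So $Z(T,\phi)$ is defined for all $\phi\in\cS$ as an element of $\CH^r(V):=\varinjlim_\Gamma\CH^r(X_\Gamma,L_r)$. For $g\in\GL_r(E)$ we have
\begin{equation}\label{eq:symmetry}
Z(xg)=\det(g)^a\,\overline{\det(g)}^{\,b}Z(x).
\end{equation}

We need two operations. First let $r=1$ and $\tilde V=V\oplus\Lambda$, with $\Lambda$ totally positive. Composition with the projection to $V$ embeds $\cH_1(V)$ in $\cH_1(\tilde V)$. The dual map sends $P(x+u)$ to $P(x)$ for $x\in V$ and $u\in\Lambda$. Combined with restriction to $X$, it defines $\mathrm{res}:\CH^1(\tilde V)\to\CH^1(V)$. For $\phi'\in\cS(\Lambda(\bA_f))$ write $\theta(\phi')=\sum_{u\in\Lambda}\phi'(u)q^{(u,u)}$.

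\begin{lemma}\label{lem:pullback}
We have
\[\sum_{m\gg0}\mathrm{res}\,Z(m,\phi\otimes\phi')\,q^m=\theta(\phi')\sum_{m\gg0}Z(m,\phi)\,q^m.\]
\end{lemma}
\begin{proof}
Consider the divisor attached to $x+u$ in the ball of $\tilde V$. If $x$ is totally positive, it meets $D$ transversally in the divisor attached to $x$, with coefficient $P(x)$. If $x\neq0$ is not totally positive, it misses $D$. If $x=0$, it contains $D$, and the excess term has coefficient $P(0)=0$.
\end{proof}

For the second operation, let $x'\in V^{r-1}$ span a totally positive space $U$ of dimension $r-1$. If $p\in\cH_r(V)$ and its first $r-1$ arguments are set equal to $x'$ and $\bar x'$, then the result depends only on the components of the last arguments in $U^\perp_\pm$. It is therefore an element of $\cH_1(U^\perp)$. Dually we obtain $j_{x'}:L_1(U^\perp)\to L_r(V)$, and
\begin{equation}\label{eq:push}
Z(x',u+y)=\iota_{U*}\,j_{x'}Z(y)\qquad(u\in U,\ y\in U^\perp\text{ totally positive}).
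\end{equation}

\begin{lemma}\label{lem:negligible}
Pullback and pushforward under a change of level preserve negligible classes. So does the map $\iota_{U*}j_{x'}:\CH^1(X_U,L_1)\to\CH^r(X,L_r)$.
\end{lemma}
\begin{proof}
Correspondences preserve null classes and homologically trivial classes. By Proposition \ref{prop:ob}(i), it remains to check that the transposed maps preserve cycles with coefficients. This is clear for a change of level and for a morphism of relative motives.

The map $\iota_U$ is a composite of $r-1$ finite unramified maps $\iota:X''\to X'$ of codimension one between smooth varieties. It is enough to show that $\iota^*$ lowers the dimension of the support in the base. Let $\tilde W$ be a resolution of an irreducible cycle whose image in $X'$ has dimension $s$. \'Etale locally, $\iota$ is the inclusion of a Cartier divisor. So $\tilde W\times_{X'}X''=Q_0\sqcup Q_1$, where the local equation vanishes identically on $\tilde W$ near points of $Q_0$, and does not do so near points of $Q_1$. The image of $Q_1$ in $X''$ has dimension less than $s$. By the excess intersection formula \cite[Chapter 6]{Fu}, $Q_0$ contributes the first Chern class of the normal bundle of $\iota$. This line bundle comes from $X''$. Rational sections of it on the images of the components of $Q_0$ show that this contribution is also supported over a subset of dimension less than $s$.
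\end{proof}

\subsection{Modular families}
Let $\psi_f$ be the finite part of the standard additive character of the adeles of $F$. We normalize $\omega$ so that the theta series of a totally positive space $\Lambda$ satisfy \eqref{eq:modular} with parallel weight $\dim\Lambda$. The group $\SU(r,r)(F)$ is generated by $\SL_r(E)$, which acts by $\phi(x)\mapsto\phi(xg)$, and by $\SL_2(F)=\SU(1,1)(F)$, which acts on the last variable. The action of $\SU(V)(\bA_f)$ on $\cS$ commutes with $\omega$. It therefore preserves the space $\Rel(V)$ of modular relations.

\begin{lemma}\label{lem:closed}
A formal family which vanishes on $\Rel(V)$ is modular.
\end{lemma}
\begin{proof}
Fix $\phi_1,\phi_2\in\cS$. As $f$ runs over modular families, the pairs $(f_{\phi_1},f_{\phi_2})$ form a finite dimensional space, since both entries are cusp forms of fixed weight and level. A finite dimensional space of sequences is cut out by finitely supported linear forms, and here these forms are modular relations. So the given family agrees with a modular family on $\phi_1$ and $\phi_2$. Each instance of \eqref{eq:modular} involves only two Schwartz functions.
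\end{proof}

\begin{lemma}\label{lem:division}
Let $r=1$, and let $f$ be a formal family for $V$ such that each $f_\phi$ is supported on a lattice. Let $\Lambda$ be totally positive, and let $\phi'\mapsto\vartheta(\phi')$ be a nonzero linear family of holomorphic modular forms satisfying \eqref{eq:modular} for $\Lambda$, with parallel weight $\dim\Lambda$. If $\phi\otimes\phi'\mapsto f_\phi\,\vartheta(\phi')$ is a modular family for $V\oplus\Lambda$, then $f$ is modular.
\end{lemma}
\begin{proof}
The common zero set of the $\vartheta(\phi')$ is a proper closed subset of $\bH^d$. It is stable under the dense subgroup $\SL_2(F)$ of $\SL_2(\R)^d$, so it is empty. Let $g_\phi$ be the quotient of the convergent series $f_\phi\vartheta(\phi')$ by $\vartheta(\phi')\neq0$. Cross multiplication shows that this meromorphic function does not depend on $\phi'$. Hence it is holomorphic, and the $g_\phi$ satisfy \eqref{eq:modular}. By Koecher's principle they are Hilbert modular forms. The ring of formal $q$-expansions is a domain, so $f_\phi$ is the expansion of $g_\phi$.
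\end{proof}

\section{Special divisors}\label{sec:divisors}
Throughout this section $r=1$ and $n\geq2$. The goal is the following result.

\begin{theorem}\label{thm:divisors}
For every $\bc\in\Rel(V)$, the class $Z(\bc)$ is negligible.
\end{theorem}

By Lemma \ref{lem:closed}, this gives Theorem \ref{thm:introC} for $r=1$. We first show that $Z(\bc)$ is null, and finish the proof in Section \ref{subsec:proofdivisors}.

\subsection{Cohomology classes}
We use two known results.
\begin{enumerate}[leftmargin=*,label=(C\arabic*)]
\item\label{item:FM} For every linear form $\lambda$ on $\varinjlim_\Gamma H^2(X_\Gamma,L_1)$, the family $\sum_m\lambda([Z(m,\phi)])q^m$ is modular. This is the theorem of Funke and Millson \cite{FM} for the quadratic space over $F$ underlying $V$ and for harmonic polynomials of degree $a+b$, pulled back to $X$ and projected to bidegree $(a,b)$. They identify the series with the cohomology class of a theta series of weight $\kappa$ attached to $\phi$.
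\item\label{item:Rag} If $n\geq3$, then $H^1(X,L_1)=0$. Indeed, by Raghunathan \cite{Rag}, a cocompact lattice in $\SU(n-1,1)$ has no $H^1$ with irreducible coefficients, except possibly for symmetric powers of the standard representation or of its dual. These are excluded because $a,b\geq1$.
\end{enumerate}
Moreover $H^0(X,L_1)=0$ for all $n\geq2$, because $\Gamma$ is Zariski dense in $\SL(V_+)$.

\begin{proposition}\label{prop:null}
For every $\bc\in\Rel(V)$, the class $Z(\bc)$ is null.
\end{proposition}
\begin{proof}
We first claim that if $n\geq3$, every homologically trivial $R\in\CH^1(X,L_1)$ is null. Write $L_1=(\cA,e,t)$ and $p=t+1$. Write $e=\sum c_ie_i$, with rational correspondences $e_i$ and with $c_i\in\C$ linearly independent over $\Q$. Since $H^0(X,L_1)=H^1(X,L_1)=0$, each $e_i$ kills the Betti cohomology of $\cA$ in degrees $2p-2$ and $2p-1$. By comparison the same holds in every realization. The kernel of the map from $H^{2p}_\nu(\cA,p)$ to geometric cohomology is filtered by subquotients of extension groups with values in these two cohomology groups. So the idempotent $e$ acts nilpotently, hence by zero, on this kernel tensored with $\C$. As $R=eR$, the claim follows.

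Now let $n\geq 2$, and let $\lambda$ be a linear form on $\CH^1(V)$ which vanishes on null classes. Take $\tilde V=V\oplus\Lambda$ of dimension at least $3$. By the claim, $\lambda\circ\mathrm{res}$ factors through cohomology. By \ref{item:FM} and Lemma \ref{lem:pullback}, the family $\theta(\phi')\sum_m\lambda(Z(m,\phi))q^m$ is modular. By Lemma \ref{lem:division}, so is $\sum_m\lambda(Z(m,\phi))q^m$. Hence $\lambda(Z(\bc))=0$ for every such $\lambda$.
\end{proof}

\subsection{Cycles in a fiber}
Let $z\in D$ map to a point of $X(\Qb)$, and let $i_z$ be the inclusion of that point. A morphism $w:\one\to i_z^*L_1^\vee$ has a cohomology class $v\in\cH_1(V)$. The cycle $i_{z*}w\in\CH_0(X,L_1^\vee)$ is homologically trivial, because $H^0(X,L_1)=0$. Every cycle with coefficients is a sum of such cycles.

\begin{lemma}\label{lem:fiber}
For $\bc\in\Rel(V)$, the element $\ob(Z(\bc),i_{z*}w)$ depends only on $\bc$, $z$ and $v$. Denote it by $o(\bc,z,v)$. Then
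\[o(\gamma\bc,\gamma z,\gamma v)=o(\bc,z,v)\qquad\text{for all }\gamma\in\SU(V)(F).\]
\end{lemma}
\begin{proof}
Independence of the level follows from Proposition \ref{prop:ob}(i). We have $i_z^*Z(x)=0$, since each branch of the divisor through the point contributes the first Chern class of a line bundle on a point. If $v=0$, then $w$ is homologically trivial in the fiber, and Proposition \ref{prop:ob}(i) gives
\[\ob(Z(\bc),i_{z*}w)=\ob(i_z^*Z(\bc),w)=0.\]
The last assertion follows by transport of structure along the isomorphism $X_\Gamma\to X_{\gamma\Gamma\gamma^{-1}}$. This isomorphism is defined over $\Qb$ and lifts to the abelian schemes up to isogeny.
\end{proof}

We next describe the possible classes $v$. Let $N\subset V_z$ be the space of Hodge classes and let $V'=N^\perp$. Then $V'$ is an irreducible Hodge structure of K3 type. By Zarhin's theorem \cite{Za}, its endomorphism algebra $K$ is a totally real or CM field, on which the adjoint involution is complex conjugation. Here $K$ contains $E$, so it is CM. In that case the same theorem says that the Hodge group is the full unitary group of $V'$, viewed as a Hermitian space over $K$.

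Thus the complexified Hodge group acts on $V_+$ through the whole of $\prod_\psi\GL(V'_\psi)$, and it fixes $v$. For a $K$-Hermitian orthogonal summand $B$, let $e_\psi(B)$ be the polynomial $(x,y)\mapsto y(x_\psi)$, where $x_\psi$ is the component of $x$ in $B_\psi$. The first fundamental theorem of invariant theory gives the following.

\begin{lemma}\label{lem:hodge}
The class $v$ is a polynomial in the $e_\psi(V')$ and in linear forms on $N_+\times N_-$.
\end{lemma}

\subsection{Proof of Theorem \ref{thm:divisors}}\label{subsec:proofdivisors}
Fix $z$, $w$ and $v$ as above. We must show that $o(\bc,z,v)=0$ for all $\bc\in\Rel(V)$. Let $s=a+1$, and let $\Lambda_1,\dots,\Lambda_s$ be copies of $K^2$ with its standard Hermitian form. Regard them as totally positive spaces over $E$ by taking traces. Put
\[\Lambda=\Lambda_1\oplus\dots\oplus\Lambda_s,\qquad\tilde V=V\oplus\Lambda,\qquad G_i=\SU\big((V'\oplus\Lambda_i)/K\big).\]
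We regard $G_i$ as a group over $\Q$. It is simply connected and almost simple, and $G_i(\R)$ is not compact. Its ball $D_i$ contains $z$. We view $z$ and $v$ as data for $\tilde V$, and write $\tilde o$ for the invariant of Lemma \ref{lem:fiber} attached to $\tilde V$.

\medskip\noindent
\emph{Step 1: splitting the class $v$.} In the expression of Lemma \ref{lem:hodge}, substitute
\[e_\psi(V')=e_\psi(V'\oplus\Lambda)-\sum_{i=1}^se_\psi(\Lambda_i)\]
and expand. Each monomial has at most $a$ factors of the form $e_\psi(\cdot)$, so there is an index $i$ for which no $e_\psi(\Lambda_i)$ occurs. That monomial is invariant under $\prod_\psi\GL((V'\oplus\Lambda_i)_\psi)$. Now apply an equivariant projection onto $\cH_1(\tilde V)$. It fixes $v$, so we obtain
\[v=v_1+\dots+v_s,\qquad v_i\in\cH_1(\tilde V)\text{ invariant under }\prod_\psi\GL((V'\oplus\Lambda_i)_\psi).\]

\medskip\noindent
\emph{Step 2: moving the pieces.} By Lemma \ref{lem:functor}, $v_i$ lifts to a morphism $\one\to L_1(\tilde V)^\vee$ over the connected variety uniformized by $D_i$. Its fibers at two algebraic points give algebraically equivalent cycles. Let $\tilde\bc\in\Rel(\tilde V)$ and $\gamma\in G_i(\Q)$. By Lemma \ref{lem:fiber} and Proposition \ref{prop:ob}(ii),
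\[\tilde o(\gamma\tilde\bc,z,v_i)=\tilde o(\tilde\bc,\gamma^{-1}z,v_i)=\tilde o(\tilde\bc,z,v_i).\]
The stabilizer of $\tilde\bc$ in $G_i(\bA_f)$ is open, and $G_i(\Q)$ is dense in $G_i(\bA_f)$ by strong approximation. So $\tilde o(\,\cdot\,,z,v_i)$ is invariant under $G_i(\bA_f)$.

Choose $h_i\in\SU(\Lambda_i/K)(\bA_f)\subset G_i(\bA_f)$ and put $\partial=\prod_i(1-h_i)$. The $h_i$ commute and preserve $\Rel(\tilde V)$. So $\partial\tilde\bc\in(1-h_i)\Rel(\tilde V)$ for every $i$, and therefore
\begin{equation}\label{eq:difference}
\tilde o(\partial\tilde\bc,z,v)=\sum_i\tilde o(\partial\tilde\bc,z,v_i)=0\qquad\text{for all }\tilde\bc\in\Rel(\tilde V).
\end{equation}

\medskip\noindent
\emph{Step 3: choosing the $h_i$.} Fix $0\neq u\in\Lambda_i$ and put $m=(u,u)$. The $m$-th coefficient of $\theta$ is the counting measure of a closed discrete subset of $\Lambda_i(\bA_f)$, which contains $u$ and is contained in $\Lambda_i$. The orbit of $u$ under $\SU(\Lambda_i/K)(\bA_f)$ is uncountable, so we can choose $h_i$ with $h_iu\notin\Lambda_i$. Then this measure is not invariant under $h_i$. Hence the family
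\[\vartheta(\phi_1\otimes\dots\otimes\phi_s)=\theta(\partial(\phi_1\otimes\dots\otimes\phi_s))=\prod_i\theta(\phi_i-h_i\phi_i)\]
is nonzero. It satisfies \eqref{eq:modular} for $\Lambda$, because $\partial$ commutes with $\omega$.

\medskip\noindent
\emph{Step 4: division.} Let $\mu$ be a linear form on $\Ob\otimes\C$. Extend the linear form $R\mapsto\mu(\ob(R,i_{z*}w))$ from the null classes to a linear form $\lambda$ on $\CH^1(V)$. Put $f_\phi=\sum_m\lambda(Z(m,\phi))q^m$. Proposition \ref{prop:ob}(i) and \eqref{eq:difference} give
\[\lambda(\mathrm{res}\,Z(\partial\tilde\bc))=\mu(\tilde o(\partial\tilde\bc,z,v))=0\qquad\text{for all }\tilde\bc\in\Rel(\tilde V).\]
By Lemma \ref{lem:pullback}, this says that the formal family $f_\phi\,\vartheta(\phi')$ vanishes on $\Rel(\tilde V)$. It is modular by Lemma \ref{lem:closed}, and then $f$ is modular by Lemma \ref{lem:division}. So for $\bc\in\Rel(V)$ we get $\mu(o(\bc,z,v))=\lambda(Z(\bc))=0$. Since $\mu$ was arbitrary, the theorem follows. \qed

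\section{Special cycles of higher codimension}\label{sec:higher}
Let $r\geq2$. Fix a linear form $\lambda$ on $\CH^r(V)$ which vanishes on negligible classes, and put $\xi_T(\phi)=\lambda(Z(T,\phi))$.

\subsection{Fourier--Jacobi coefficients}
Fix $\Gamma$ and a totally positive definite matrix $T'$ of size $r-1$. For $u\in E^{r-1}$ and $m\in F$ put
\[T(u,m)=\begin{pmatrix}T'&T'u\\ u^*T'&m+u^*T'u\end{pmatrix},\qquad\text{so that }\det T(u,m)=m\det T'.\]
Let $x'\in V^{r-1}$ have Gram matrix $T'$ and span $U$. Extend $\lambda\circ\iota_{U*}j_{x'}$ from $\CH^1(X_U,L_1)$ to $\CH^1(U^\perp)$ by normalized traces. By Lemma \ref{lem:negligible}, it vanishes on negligible classes. By Section \ref{sec:divisors}, it defines a modular family $f^{x'}$ for $U^\perp$, of weight $\kappa'=\kappa-(r-1)$.

For $\tau\in\bH^d$ and $\phi\in\cS^\Gamma$, define a Schwartz function $\cF(\tau)\phi$ on $\bA_{E,f}^{r-1}$ by
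\[(\cF(\tau)\phi)(u)=\sum_{x'\in\Gamma\backslash V^{r-1},\ (x',x')=T'}f^{x'}_{\phi(x',\,x'u+\,\cdot\,)}(\tau).\]
Write $\cF(\tau)=\sum_{m\gg0}\cF_mq^m$. By \eqref{eq:push},
\begin{equation}\label{eq:coefficients}
(\cF_m\phi)(u)=\xi_{T(u,m)}(\phi)\qquad\text{for }u\in E^{r-1}.
\end{equation}
Let $\omega_{T'}$ be the Weil representation of $\SL_2$ attached to $(E^{r-1},T')$. The Weil representation attached to $V=U\oplus U^\perp$ is the tensor product of those attached to $U$ and $U^\perp$. Hence
\begin{equation}\label{eq:jacobi}
\cF(\gamma\tau)\,\omega(\gamma)=j(\gamma,\tau)^{\kappa'}\omega_{T'}(\gamma)\,\cF(\tau)\qquad\text{for }\gamma\in\SL_2(F).
\end{equation}

\subsection{Growth of the coefficients}
\begin{proposition}\label{prop:growth}
For each $\phi$, the numbers $|\xi_T(\phi)|$ are bounded by a polynomial in $\tr_{F/\Q}\tr\,T$.
\end{proposition}
\begin{proof}
Fix an $\mathcal O_E$-lattice $\fL\subset V$ on which the form is integral, and let $\fL'$ be its dual for $\tr_{E/\Q}(\cdot,\cdot)$. Choose $\Gamma$ preserving $\fL$ and acting trivially on $\fL'/\fL$. Identify $V^r$ with $\Hom_E(E^r,V)$. For an $\mathcal O_E$-lattice $\fP\subset E^r$, let $\cS(\fP)\subset\cS^\Gamma$ be spanned by the characteristic functions of the cosets of $\Hom(\fP,\hat\fL)$ in $\Hom(\fP,\hat\fL')$. Any given $\phi$ lies in $\cS(\mathcal O_E^r)$ if $\fL$ is small enough. Define
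\[\beta(\fP,T)=(\det T)^{-(a+b)/2}\max_\phi|\xi_T(\phi)|,\qquad\delta(\fP,T)=[\mathcal O_E^r:\fP]\,\Nm_{F/\Q}(\det T).\]
Here $\phi$ runs over these characteristic functions, $\det T$ is taken in $F\subset\R$, and the index is the generalized index of lattices. By \eqref{eq:symmetry}, $\beta$ and $\delta$ depend only on the isometry class of $(\fP,T)$.

If $\beta(\fP,T)\neq0$, the values of $T$ on $\fP$ lie in the fixed fractional ideal generated by $(\fL',\fL')$. We consider only pairs with this property. There are finitely many classes of them with $\delta$ bounded. So $\delta$ is bounded below, and
\[B(t)=\sup\{\beta(\fP,T):\delta(\fP,T)\leq t\}\]
is finite. It is enough to show that $B$ has polynomial growth. Below, implied constants and the constants $C_i$ do not depend on $(\fP,T)$.

\medskip\noindent
\emph{Step 1: reduction of $T$.} Suppose that $\delta(\fP,T)\leq t$. By Minkowski's theorem, the dual lattice has a nonzero vector $y$ with $\Nm_{F/\Q}(y,y)\ll\delta(\fP,T)^{-1/r}$. Its kernel is a primitive sublattice $\fP'$ of rank $r-1$. By Steinitz's theorem we may choose coordinates such that $\fP'=\fa_1\oplus\dots\oplus\fa_{r-1}$ and $\fP=\fP'\oplus\fa$, with all the ideals in a fixed finite set. The upper left block $T'$ of $T$ then satisfies
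\[1\ll Q:=\Nm_{F/\Q}(\det T')\ll t^{1-1/r}.\]
We use the function $\cF$ attached to this $T'$. For a fractional ideal $\fb$, let $\|\cdot\|_\fb$ be the operator norm on $\cS(\fP'\oplus\fb)$, with $L^2$-norms on source and target. Put
\[b(m,\fb)=m^{-\kappa'/2}\|\cF_m\|_\fb,\]
where powers with exponent $\kappa'/2$ are products over the real places.

\medskip\noindent
\emph{Step 2: a quantitative Sturm bound.} The function $(\mathrm{Im}\,\tau)^{\kappa'/2}\|\cF(\tau)\|_\fa$ is bounded, because the entries of $\cF$ are cusp forms. Let $\Phi$ be its supremum. The space $\cS(\fP)$ is stable under a diagonal conjugate $K_\fa$ of $\SL_2(\hat{\mathcal O}_F)$, and Weil representations are unitary. So by \eqref{eq:jacobi} the function is invariant under $\SL_2(F)\cap K_\fa$. Modulo this group, $\bH^d$ is covered by finitely many sets $\gamma^{-1}\mathfrak S$. Here $\gamma\in\SL_2(F)$, and $\mathfrak S$ is the set where all coordinates of $\mathrm{Im}\,\tau$ are at least a fixed $\epsilon>0$. We include $\gamma=1$ among these elements.

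For each such $\gamma$, the Iwasawa decomposition relative to $K_\fa$ gives
\[\omega(\gamma)\cS(\fP)=\omega\begin{pmatrix}1&c\\0&1\end{pmatrix}\cS(\fP'\oplus\fb)\]
for a finite adele $c$ and an ideal $\fb$. These ideals form a fixed finite set, over which $\fb$ ranges from now on. The unipotent element multiplies $(\cF_m\phi)(u)$ by $\psi_f(c(m+u^*T'u))$, so it does not change the norm of $\cF_m$. Computing Fourier coefficients at $\mathrm{Im}\,\tau=m^{-1}$, and summing the Fourier series on $\mathfrak S$, we get
\begin{equation}\label{eq:twobounds}
b(m,\fb)\ll\Phi,\qquad\Phi\ll\max_\fb\sum_{m\gg0}b(m,\fb)\,e^{-\pi\epsilon\,\tr_{F/\Q}(m)}.
\end{equation}

If $b(m,\fb)\neq0$, then $\det T'$ and $m\det T'$ lie in a fixed fractional ideal. So $m\in Q_0^{-1}\mathcal O_F$ for a positive integer $Q_0\ll Q$ which does not depend on $m$. Over the totally positive elements of this lattice, $\sum_me^{-\pi\epsilon\,\tr_{F/\Q}(m)/2}\ll Q^d$. Take $Y=C_1\log(2+Q)$ with $C_1$ large. By the first bound in \eqref{eq:twobounds}, the terms with $\tr_{F/\Q}(m)>Y$ contribute at most $\Phi/2$ to the second. Hence, for every $m$,
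\begin{equation}\label{eq:sturm}
b(m,\fa)\ll Q^d\max\{b(m',\fb):\tr_{F/\Q}(m')\leq Y\}.
\end{equation}

\medskip\noindent
\emph{Step 3: iteration.} There is a fixed positive integer $C_2$ such that, for $\phi\in\cS(\fP'\oplus\fb)$, the function $\cF_m\phi$ is invariant under $C_2\hat{\mathcal O}_E^{r-1}$ and is supported on $\{u:T'u\in C_2^{-1}\hat{\mathcal O}_E^{r-1}\}$. This set has volume $\ll Q^2$. Since $E^{r-1}$ is dense in $\bA_{E,f}^{r-1}$, formula \eqref{eq:coefficients} gives
\[\max_u\beta(\fP'\oplus\fb,T(u,m))\ \ll\ \frac{\Nm_{F/\Q}(m)^{(n-r+1)/2}}{(\det T')^{(a+b)/2}}\,b(m,\fb)\ \ll\ Q\max_u\beta(\fP'\oplus\fb,T(u,m)).\]
Write $T=T(u,m)$ and insert these bounds in \eqref{eq:sturm}. The powers of $\det T'$ cancel. We have $\Nm_{F/\Q}(m)\ll t$. Each $m'$ which contributes satisfies $Q^{-1}\ll\Nm_{F/\Q}(m')\leq Y^d$, and $\delta(\fP'\oplus\fb,T(u',m'))\ll QY^d$ for all $u'$. Since $Q\ll t^{1-1/r}$, we conclude that
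\[B(t)\leq t^{C_3}B\big(t^{1-1/(2r)}\big)\]
for all large $t$. Iterating this inequality gives $B(t)\ll t^{2rC_3}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:introC}}
The case $r=1$ was settled in Section \ref{sec:divisors}. Let $r\geq2$. By Proposition \ref{prop:growth}, the series $f_\phi(\tau)=\sum_T\xi_T(\phi)q^T$ converges absolutely. By \eqref{eq:symmetry}, it satisfies \eqref{eq:modular} for $\gamma\in\SL_r(E)$. By \eqref{eq:coefficients} we may rearrange it as
\[f_\phi(\tau)=\sum_{T'}\Theta_{T'}\big(\tau,\cF^{T'}(\tau_{rr})\phi\big),\qquad\Theta_{T'}(\tau,\phi'')=\sum_{u\in E^{r-1}}\phi''(u)\,q^{T(u,0)}.\]
Here $\tau_{rr}\in\bH^d$ is the last diagonal entry of $\tau$, and the superscript records the dependence of $\cF$ on $T'$. The function $\Theta_{T'}$ is a Jacobi theta series. For $\gamma$ in the copy of $\SL_2(F)$ in the last coordinate, it satisfies
\[\Theta_{T'}(\gamma\tau,\omega_{T'}(\gamma)\phi'')=j(\gamma,\tau)^{r-1}\Theta_{T'}(\tau,\phi'').\]
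Together with \eqref{eq:jacobi}, this proves \eqref{eq:modular} for these $\gamma$. The two subgroups generate $\SU(r,r)(F)$, so $f$ is modular. \qed

\subsection{Proof of Theorem \ref{thm:introA} and Corollary \ref{cor:introB}}
Let $\bc$ be a modular relation. By Theorem \ref{thm:introC}, every linear form on $\CH^r(V)$ which vanishes on negligible classes also vanishes on $Z(\bc)$. So $Z(\bc)$ is negligible at some level. By Lemma \ref{lem:negligible}, it is negligible at the given level. This proves Theorem \ref{thm:introA}; the element $\alpha$ is unique because $\Qb^\times\otimes\Q$ injects into each $\bK_\nu$.

In the situation of Corollary \ref{cor:introB}, the periods lie in $(\prod_\nu\bK_\nu)\otimes k'$, so $\alpha\in\Qb^\times\otimes k'$. The $\ell$-adic period is invariant under $\mathrm{Gal}(\Qb/k)$, because the cycles are defined over $k$. Hence $\alpha\in k^\times\otimes k'$, and we may write $\alpha=\sum_i\alpha_i\otimes c_i$. Applying $\log|\cdot|$ to the Hodge periods gives (i), and applying $\mathrm{ord}_v$ to the $\ell$-adic periods gives (ii). Part (iii) is the product formula for the $\alpha_i$. \qed

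\end{document}
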